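\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dr}{\,\frac{\mathrm{d}r}{r}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\XR}{X_{\mathsf R}}
\newcommand{\YR}{Y_{\mathsf R}}
\newcommand{\DR}{D_{\mathsf R}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title[The Riesz transform and removable intrinsic graphs]{The Riesz transform and removable subsets of intrinsic Lipschitz graphs in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
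\maketitle

\begin{abstract}
Chousionis, Li and Young found an intrinsic Lipschitz graph in the first Heisenberg group on which the Riesz transform is not $L_2$--bounded. We determine all such graphs: up to constants, the norm of the Riesz transform is the square root of the Carleson norm of the squared vertical $\beta$--numbers. We also show that a compact subset of an intrinsic Lipschitz graph is removable for Lipschitz harmonic functions exactly when the associated square function is infinite almost everywhere on it. As a consequence, there is a removable intrinsic $C^1$ surface. The Riesz transform is unbounded on each of its subsets of positive measure, and principal values diverge almost everywhere on it.
\end{abstract}

\tableofcontents

\section{Introduction}

The codimension--$1$ Riesz transform in $\R^n$ is $L_2$--bounded on Lipschitz graphs, by a theory that starts with Calder\'on \cite{Cal} and Coifman, McIntosh and Meyer \cite{CMM}. It follows that a subset of such a graph with positive surface measure is never removable for Lipschitz harmonic functions. Conversely, by work of David and Mattila \cite{DM} and of Nazarov, Tolsa and Volberg \cite{NToV}, a non-removable compact set of finite $\cH^{n-1}$ measure has a rectifiable part of positive measure.

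The same objects exist in the Heisenberg group $\HH$ with its Kor\'anyi metric $d$. Harmonic functions are the solutions of $\Delta u=0$, where $\Delta=X^2+Y^2$ is the sub-Laplacian. The Riesz kernel is the horizontal gradient $\mathsf R=\nabla\Psi$ of the fundamental solution. For a signed measure $\nu$, let
$$T_t\nu(p)=\int_{d(p,q)>t}\mathsf R(q^{-1}p)\ud\nu(q),\qquad T_*\nu(p)=\sup_{t>0}|T_t\nu(p)|.$$
For $E\subset\HH$, write $L_2(E)=L_2(\cH^3|_E)$, identify a function $f$ on $E$ with the measure $f\cH^3|_E$, and let $\|T\|_E$ be the supremum of the norms of the operators $T_t$ on $L_2(E)$. We say that $T$ is \emph{bounded} in $L_2(E)$ if $\|T\|_E<\infty$. A compact set $E$ is \emph{removable} if, for each open $W\supset E$, every Lipschitz function on $W$ that is harmonic in $W\setminus E$ is harmonic in $W$. Removability in $\HH$ was first studied by Chousionis and Mattila \cite{CM}.

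The role of Lipschitz graphs is played by the intrinsic Lipschitz graphs of Franchi, Serapioni and Serra Cassano \cite{FSS06}. Chousionis, F\"assler and Orponen \cite{CFO} proved that $T$ is bounded on compactly supported intrinsic $C^{1,\alpha}$ graphs; see \cite{CLZ} for groups of step two. F\"assler and Orponen \cite{FO} proved boundedness under a Dini condition on the vertical oscillation of the graph. In the other direction, Chousionis, Li and Young \cite[Theorem 1.1]{CLY} constructed a compactly supported intrinsic Lipschitz graph $\Gamma$ with $\|T\|_\Gamma=\infty$. Their graph is glued from countably many smooth pieces, and $T$ is bounded on each piece. They asked whether principal values can fail to exist almost everywhere, and whether a subset of positive measure of an intrinsic Lipschitz graph can be removable \cite[Question 1.6]{CLY}. Both can happen, even on a graph of class $C^1_\HH$, that is, one which is locally a level set of a function with continuous nonvanishing horizontal gradient.

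\begin{thm}\label{thm:example}
For every $\epsilon>0$ there is a function supported in $[0,1]^2$, with intrinsic gradient bounded by $\epsilon$, whose intrinsic graph $\Gamma$ is intrinsic Lipschitz and of class $C^1_\HH$, and such that the part $\Sigma$ of $\Gamma$ over $[0,1]^2$ has the following properties.
\begin{enumerate}
\item $T$ is unbounded in $L_2(E)$ for every Borel set $E\subset\Sigma$ with $\cH^3(E)>0$.
\item For every $f\in L_1(\Gamma)$, we have $T_*f=\infty$ almost everywhere on $\Sigma\cap\{f\ne0\}$.
\item $\Sigma$ is removable, although $0<\cH^3(\Sigma)<\infty$.
\end{enumerate}
\end{thm}

In fact, these three properties are generic in the sense of Baire; see Proposition~\ref{prop:generic}. We deduce them from two theorems that hold for all intrinsic Lipschitz graphs. For $p\in\Gamma$ and $r>0$, let
$$\beta(p,r)=\inf_P r^{-3}\int_{B(p,r)\cap\Gamma}\frac{d(q,P)}{r}\ud\cH^3(q),$$
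where $P$ runs over vertical planes, and let
$$J(p)=\int_0^1\beta(p,r)^2\dr,\qquad
\cC(\Gamma)=\sup_{p_0\in\Gamma,\,R>0}R^{-3}\int_{B(p_0,R)\cap\Gamma}\int_0^R\beta(p,r)^2\dr\ud\cH^3(p).$$

\begin{thm}\label{thm:norm}
If $\Gamma\subset\HH$ is a $\lambda$--intrinsic Lipschitz graph, then
$$1+\|T\|_\Gamma^2\approx_\lambda 1+\cC(\Gamma).$$
In particular, $T$ is bounded in $L_2(\Gamma)$ if and only if $\cC(\Gamma)<\infty$.
\end{thm}

\begin{thm}\label{thm:pointwise}
Let $\Gamma\subset\HH$ be an intrinsic Lipschitz graph and let $\Gamma_\infty=\{p\in\Gamma: J(p)=\infty\}$.
\begin{enumerate}
\item If $f\in L_1(\Gamma)$, then $\lim_{t\to0}T_tf$ exists almost everywhere on $\Gamma\setminus\Gamma_\infty$, and $T_*f=\infty$ almost everywhere on $\Gamma_\infty\cap\{f\ne0\}$.
\item A Borel set $E\subset\Gamma$ has a subset of positive measure on which $T$ is $L_2$--bounded if and only if $\cH^3(E\setminus\Gamma_\infty)>0$.
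\item A compact set $E\subset\Gamma$ is removable if and only if $\cH^3(E\setminus\Gamma_\infty)=0$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:norm} answers Questions 1.4 and 6.4 of \cite{CLY}. The closest result in another geometry is a recent theorem of Hoffman \cite{Hof}: on a parabolic Lipschitz graph with small constant, boundedness of the parabolic Riesz transform implies the parabolic version of $\cC(\Gamma)<\infty$. Our method is different and needs no smallness. We treat only subsets of graphs in the first Heisenberg group.

The estimate from below for $T$ comes from the following observation. A Lipschitz harmonic function on one side of $\Gamma$ has a bounded flux through $\Gamma$, and the martingale differences of a bounded function are square summable. Regularity for the Neumann problem turns this into a square function bound for the distance to affine functions, with no hypothesis on $\beta$. If a single layer potential is Lipschitz, it is therefore close to an affine function on each side. The two affine functions differ where the density is nonzero, and $\Gamma$ must lie near the plane on which they agree.

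For the estimate from above, we test $T$ on the horizontal normal. As in \cite{FO}, the divergence theorem reduces the problem to a vertical derivative. Up to errors that are quadratic in $\beta$, this is a derivative along the vertical lines of the parameter plane, and Plancherel's theorem in one variable applies.

\subsection{Roadmap}
Section~\ref{sec:prelim} collects notation and standard facts. In Section~\ref{sec:construction} we construct graphs with $J=\infty$ almost everywhere. Section~\ref{sec:harmonic} contains the estimate for Lipschitz harmonic functions, and Section~\ref{sec:upper-beta} uses it to bound $\beta$--numbers in terms of $T$. Section~\ref{sec:upper-T} bounds $T$ in terms of $\beta$--numbers. The three theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Unless we say otherwise, implicit constants and the letter $C$ depend only on the intrinsic Lipschitz constant $\lambda$.

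\subsection{Heisenberg group}
We replace the exponential coordinate $z$ of \cite{CLY} by $z-xy/2$. Then $\HH=\R^3$, with
\begin{gather*}
(x,y,z)(x',y',z')=(x+x',y+y',z+z'-yx'),\\
\|(x,y,z)\|^4=(x^2+y^2)^2+16(z+xy/2)^2,\qquad d(p,q)=\|q^{-1}p\|.
\end{gather*}
The left-invariant fields are $X=\partial_x-y\partial_z$, $Y=\partial_y$ and $Z=[X,Y]=\partial_z$, and $\nabla=(X,Y)$. The right-invariant fields are $\XR=X+yZ$ and $\YR=Y-xZ$. We write $pY^t=(x,y+t,z)$ and $\Pi(x,y,z)=(x,z)$. Let $\delta_t(x,y,z)=(tx,ty,t^2z)$ and $\theta=\delta_{-1}$. The words \emph{even} and \emph{odd} for functions on $\HH$ refer to $\theta$. An \emph{affine} function has the form $\ell=c_0+c_1x+c_2y$. If $\nabla\ell\neq0$, then $\{\ell=0\}$ is a \emph{vertical plane}, and its distance to $q$ is $|\ell(q)|/|\nabla\ell|$.

Convolution is defined by $(\nu*k)(p)=\int k(q^{-1}p)\ud\nu(q)$. Thus $X(\nu*k)=\nu*Xk$ and $(X\nu)*k=\nu*\XR k$, and likewise for $Y$. For $k\in C_c^\infty(\HH)$ we put $k_r=r^{-4}k\circ\delta_{1/r}$. The fundamental solution $\Psi$ is a constant multiple of $\|\cdot\|^{-2}$ \cite{Fol}, and $\Delta(\nu*\Psi)=(\Delta\nu)*\Psi=\nu$ for compactly supported distributions $\nu$.

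\subsection{Intrinsic Lipschitz graphs}
The intrinsic graph of a continuous function $\phi\colon\R^2\to\R$ is $\Gamma=\{y=\phi(x,z)\}$. It is \emph{$\lambda$--intrinsic Lipschitz}, where $0<\lambda<1$, if $|y(p)-y(q)|\le\lambda d(p,q)$ for all $p,q\in\Gamma$. Let $\Omega=\{y>\phi(x,z)\}$ and $\chi=\one_\Omega$. Applying $\theta$ transfers statements about $\Omega$ to the other side of $\Gamma$.

We identify functions on $\Gamma$ with functions of $(x,z)$, and we let $\mu$ be the measure $\mathrm dx\ud z$ on $\Gamma$. It is Ahlfors $3$--regular and comparable to $\cH^3|_\Gamma$, so from now on we use $\mu$ in place of $\cH^3|_\Gamma$. Moreover,
\begin{equation}\label{eq:height}
|y(p)-\phi(\Pi(p))|\approx d(p,\Gamma),\qquad |\phi(x,z)-\phi(x,z')|\lesssim|z-z'|^{1/2};
\end{equation}
see \cite[Section 2.3]{CLY}. The first estimate shows that the $\lambda$--intrinsic Lipschitz graphs through $\zero$ form a compact family under locally uniform convergence of $\phi$.

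We have $Y\chi=\mu$. The cone condition makes $\chi$ monotone along the flow of $Y+tX$ for small $|t|$. Hence
\begin{equation}\label{eq:normal}
\nabla\chi=n\mu,\qquad n=(-s,1),\qquad \|s\|_\infty\lesssim1 .
\end{equation}
The function $s$ is the \emph{intrinsic gradient}. Testing \eqref{eq:normal} on functions that are independent of $y$ near $\Gamma$ gives $s=\partial_x\phi-\frac12\partial_z(\phi^2)$ as distributions.

\begin{lemma}\label{lem:trace}
Let $w$ be Lipschitz on $\overline\Omega$, let $p\in\Gamma$ and let $r>0$. There is a constant $c$ such that, for all $0\le t\le r$,
$$\int_{B(p,r)}|w(qY^t)-c|^2\ud\mu(q)\lesssim r\int_{\Omega\cap B(p,Cr)}|\nabla w|^2.$$
Also, a $C^1$ function on $\Omega$ with $|\nabla w|\le1$ extends to a $C$--Lipschitz function on $\overline\Omega$.
\end{lemma}
\begin{proof}
For $q\in B(p,r)$ we have $d(qY^\tau,pY^\tau)\lesssim r+\sqrt{r\tau}$, while $d(pY^\tau,\Gamma)\approx\tau$. So for a large constant $A$, the points $qY^\tau$ with $Ar\le\tau\le(A+1)r$ lie in a ball $B'$ of radius $C\sqrt A\,r$, and a large multiple of $B'$ lies in $\Omega$. Let $c$ be the mean of $w$ on $B'$. We have
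$$|w(qY^t)-w(qY^\tau)|^2\lesssim r\int_0^{(A+1)r}|Yw(qY^\sigma)|^2\ud\sigma.$$
Average over $\tau$, integrate over $q$, and apply the Poincar\'e inequality \cite{Jer} in $B'$. For the last assertion, join two points of $\Omega\cap B(p,r)$ by moving them along $Y$ into $B'$.
\end{proof}

\begin{lemma}\label{lem:flux}
Let $W$ be open and let $u$ be harmonic in $\Omega\cap W$, with $|\nabla u|\le1$. There is a function $N$ on $\Gamma\cap W$, called the \emph{flux} of $u$, such that $|N|\lesssim1$ and
$$\int_\Omega\nabla u\cdot\nabla w=-\int Nw\ud\mu\qquad\text{for all }w\in\Lip_c(W).$$
The flux of an affine function $\ell$ is $n\cdot\nabla\ell$.
\end{lemma}
\begin{proof}
Test the equation with $w\chi\min\{1,(t^{-1}d(\cdot,\Gamma)-1)_+\}$ and let $t\to0$. By \eqref{eq:height}, this gives $|\int_\Omega\nabla u\cdot\nabla w|\lesssim\int|w|\ud\mu$, so $N$ exists by duality. The last assertion is \eqref{eq:normal}.
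\end{proof}

\subsection{$\beta$--numbers}
Note that $\beta\lesssim1$, and that $\beta(p,r)\lesssim\beta(p',r')$ if $B(p,r)\subset B(p',r')$ and $r'\lesssim r$. For $p\in\Gamma$, let $V(p,r)=\Pi(B(p,r))$ and
$$\gamma_\phi(\Pi(p),r)=r^{-4}\min_L\int_{V(p,r)}|\phi(x,z)-L(x)|\ud x\ud z,$$
where $L$ runs over affine functions of $x$. Let $L_{p,r}$ be a minimizer. Comparison with the constant $y(p)$ shows that its slope is $O(1)$. By \cite[Lemma 4.2]{CLY},
\begin{equation}\label{eq:gamma}
\gamma_\phi(\Pi(p),r)\lesssim\beta(p,Cr).
\end{equation}
Let $\beta^*(p,r)=r^{-1}\int_0^r\beta(p,t)\ud t$. The next lemma is the telescoping argument of Dorronsoro \cite{Dor}.

\begin{lemma}\label{lem:telescope}
If $p,q\in\Gamma$ and $\Pi(q)\in V(p,r)$, then $|y(q)-L_{p,r}(x(q))|\lesssim r\beta^*(q,Cr)$.
\end{lemma}
\begin{proof}
Choose $r'\approx r$ with $V(p,r)\subset V(q,r')$, and let $L_j=L_{q,2^{-j}r'}$. By \eqref{eq:gamma} and the equivalence of norms on affine functions, at $x(q)$ we have
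$$|L_{p,r}-L_0|\lesssim r\beta(q,Cr),\qquad |L_j-L_{j+1}|\lesssim2^{-j}r\beta(q,C2^{-j}r).$$
Since $L_j(x(q))\to y(q)$, the lemma follows by summing.
\end{proof}

To obtain the sharp exponent in Theorem~\ref{thm:norm}, and nowhere else, we use the strong geometric lemma of Chousionis, Li and Young \cite[Theorem 1.3]{CLY4}:
\begin{equation}\label{eq:sgl}
\int_{B(p_0,R)}\int_0^R\beta(p,r)^4\dr\ud\mu(p)\lesssim R^3\qquad(p_0\in\Gamma,\ R>0).
\end{equation}

\subsection{Singular integrals}\label{sec:sio}
Let $\nu$ be a finite signed measure with $|\nu|(B(p,r))\le r^3$ for all $r$. The standard estimates for $\mathsf R$ give, for $d(p,p')\le t$,
\begin{equation}\label{eq:cz}
|(\nu*\mathsf R)(p')-T_{2t}\nu(p)|\lesssim1+\int_{d(p,q)\le 2t}d(p',q)^{-3}\ud|\nu|(q).
\end{equation}
If $E\subset\Gamma$ and $\|T\|_E<\infty$, then $T_*$ is bounded on $L_2(E)$, with norm $\lesssim1+\|T\|_E$ \cite{NTV98}.

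We use the $Tb$ theorem \cite{DJS,HM} in the following form. Let $S$ be an operator on $(\Gamma,\mu)$ whose kernel is bounded, vanishes far from the diagonal, and satisfies the standard $3$--dimensional Calder\'on--Zygmund estimates with constants $O(1)$. Let $|b|\lesssim1$ and $\operatorname{Im}b=1$. If
\begin{equation}\label{eq:testing}
\int_{B(p_0,R)}\Big(|S(b\one_{B(p,R)})(p)|+|S^t(b\one_{B(p,R)})(p)|\Big)\ud\mu(p)\le\Lambda R^3
\end{equation}
for all $p_0\in\Gamma$ and $R>0$, then $\|S\|_{L_2\to L_2}\lesssim1+\Lambda$. Indeed, on $B(p_0,R)$ the function $Sb(p)-S(b\one_{B(p,R)})(p)$ has oscillation $O(1)$, so $Sb$, and likewise $S^tb$, has BMO norm $\lesssim1+\Lambda$. If $\eta$ is a normalized Lipschitz bump on $B(p_0,R/2)$, then $S(b\eta)(p)=\eta(p)S(b\one_{B(p,R)})(p)+O(1)$ on that ball, which gives weak boundedness.

\section{Construction}\label{sec:construction}

Let $U=(0,1)^2$. For $\phi\in C_c^\infty(U)$, let $s_\phi=\partial_x\phi-\phi\,\partial_z\phi$. Let $\cX$ be the closure of the set of pairs $(\phi,s_\phi)$ in the uniform norm. If $(\phi,s)\in\cX$, then the graph of $\phi$ is intrinsic Lipschitz, with constant depending only on $\|s\|_\infty$ \cite{CMPS}, and it is of class $C^1_\HH$, with intrinsic gradient $s$ \cite{ASV}.

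\begin{prop}\label{prop:generic}
For every $(\phi,s)$ in a dense $G_\delta$ subset of $\cX$, we have $J=\infty$ almost everywhere on the part of the graph over $U$.
\end{prop}

As in \cite{NY,CLY}, we add oscillations that follow the characteristic curves. Let $I_\phi(v)=\int_0^1\gamma_\phi(v,r)^2\dr$. For $v=(x,z)$,
\begin{equation}\label{eq:gamma-explicit}
\gamma_\phi(v,r)=r^{-4}\min_L\int_{V(\zero,r)}|\phi(x+x',z+z'-\phi(v)x')-L(x')|\ud x'\ud z'.
\end{equation}
Thus $\gamma_\phi(v,r)$ is jointly continuous in $(\phi,v,r)$, and $\gamma_\phi(v,r)\lesssim_\phi r$ when $\phi$ is smooth.

\begin{lemma}\label{lem:corrugation}
There is an absolute constant $c>0$ with the following property. Given $\phi,\alpha,w\in C_c^\infty(U)$ and $\epsilon>0$, there is $\phi'\in C_c^\infty(U)$ such that, on $U$,
$$|\phi'-\phi|\le\epsilon,\qquad |s_{\phi'}-s_\phi|\le\tfrac12\alpha^2+\epsilon,\qquad I_{\phi'}\ge I_\phi+c\alpha^2-\epsilon,$$
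and $|\int_Uw(s_{\phi'}-s_\phi)|\le\epsilon$.
\end{lemma}
\begin{proof}
Let $t$ solve $\partial_xt-\phi\,\partial_zt=0$ with $t(0,z)=z$. Then $t$ is smooth and $t_z=\partial_zt>0$. For small $\rho>0$, put
$$\phi'=\phi+\rho\,\alpha\,t_z^{-1/2}\sin(t/\rho^2).$$
Error terms below are uniform on $U$ as $\rho\to0$. Since $\partial_x-\phi\partial_z$ annihilates the sine,
$$s_{\phi'}=s_\phi-\tfrac12\alpha^2\sin(2t/\rho^2)+O(\rho).$$
This gives the bound on $s_{\phi'}-s_\phi$. The bound on the integral follows by integrating by parts in $z$.

Fix $v$, let $\varrho=\rho\,t_z(v)^{-1/2}$, and let $\varrho\le r\le2\varrho$. The set $V(\zero,r)$ contains the rectangle $|x'|\le\varrho/2$, $|z'|\le\varrho^2/8$. On this rectangle, the value of $\phi'$ that appears in \eqref{eq:gamma-explicit} has the form
$$c_1(x')+\varrho\,\alpha(v)\sin\big(c_2(x')+z'/\varrho^2\big)+O(\rho^2).$$
On an interval of length $1/4$, the $L_1$ distance from the sine to the constants is bounded below. As $L$ does not depend on $z'$, we get $\gamma_{\phi'}(v,r)\gtrsim|\alpha(v)|-O(\rho)$. Hence, for each fixed $\tau\in(0,1)$,
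$$I_{\phi'}(v)\ge\int_\tau^1\gamma_\phi(v,r)^2\dr+c\alpha(v)^2-o(1).$$
The integral is $I_\phi(v)-O_\phi(\tau^2)$. Choose $\tau$ small, and then $\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
For $j\ge2$, let $\cX_j$ consist of the pairs for which $|\{v\in U:I_\phi(v)>j\}|>1-1/j$. By Fatou's lemma, $I_\phi(v)$ is lower semicontinuous in $\phi$, and $\cX_j$ is open. By \eqref{eq:gamma} and Baire's theorem, it suffices to show that $\cX_j$ is dense.

Let $\phi_0\in C_c^\infty(U)$ and $0<\delta<1$. Choose $\eta\in C_c^\infty(U)$ with $0\le\eta\le1$ and $|U\cap\{\eta\ne1\}|<1/(2j)$. Choose a smooth $h\colon\R\to[0,1]$ that equals $1$ on $[-\delta/2,\delta/2]$ and vanishes outside $[-3\delta/4,3\delta/4]$. Let $0<a<\delta/4$, let $M=\lceil4j/(ca)\rceil$, and let $\epsilon<\min\{a^2/4,\delta/(8M)\}$. For $0\le k<M$, obtain $\phi_{k+1}$ from $\phi_k$ by Lemma~\ref{lem:corrugation}, with
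$$w=w_k:=s_{\phi_k}-s_{\phi_0},\qquad\alpha=\sqrt a\,\eta\,h(w_k).$$
By induction, $|w_k|\le7\delta/8+k\epsilon$. So $(\phi_M,s_{\phi_M})$ is within $\delta$ of $(\phi_0,s_{\phi_0})$. Also,
$$\|w_{k+1}\|_2^2\le\|w_k\|_2^2+2\epsilon+(a/2+\epsilon)^2\le\|w_k\|_2^2+a^2,$$
so $\|w_k\|_2^2\le Ma^2$. By Chebyshev's inequality, the set where $|w_k|>\delta/2$ for at least half of the indices $k<M$ has measure at most $8Ma^2/\delta^2$. This is less than $1/(2j)$ when $a$ is small. At every other point where $\eta=1$, we have $I_{\phi_M}\ge caM/2-1>j$.
\end{proof}

\section{Lipschitz harmonic functions on one side of a graph}\label{sec:harmonic}

Let $u$ be harmonic in $\Omega$, with $|\nabla u|\le1$ and flux $N$. For $p\in\Gamma$, define the \emph{excess}
$$\cE(p,r)=\min_{c\in\R^2}\Big(r^{-4}\int_{\Omega\cap B(p,r)}|\nabla u-c|^2\Big)^{1/2}.$$
The minimum is attained at a vector with $|c|\le1$, and $\cE\lesssim1$.

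\begin{prop}\label{prop:excess}
For all $p_0\in\Gamma$ and $R>0$,
$$\int_{B(p_0,R)}\int_0^R\cE(p,r)^2\dr\ud\mu(p)\lesssim R^3.$$
\end{prop}

We measure the oscillation of $f\in L_\infty(\mu)$ in a weak norm, in the spirit of Tolsa's $\alpha$--numbers \cite{Tol}:
$$a_f(p,r)=\min_{c\in\R}\,\sup\Big\{r^{-2}\Big|\int(f-c)w\ud\mu\Big|: w\in\Lip_c(B(p,r)),\ \|\nabla w\|_{L_2(\Omega)}\le1\Big\}.$$

\begin{lemma}\label{lem:alpha}
For $p_0\in\Gamma$ and $R>0$, we have $\int_{B(p_0,R)}\int_0^Ra_f(p,r)^2\dr\ud\mu(p)\lesssim\|f\|_\infty^2R^3$.
\end{lemma}
\begin{proof}
There are boundedly many systems of dyadic cubes on $\Gamma$ such that each set $\Gamma\cap B(p,r)$ lies in a cube $Q_0$ of one of them, with side length $l(Q_0)\approx r$ \cite{HK}. Let $c$ be the mean of $f$ on $Q_0$, and expand $f-c=\sum_{Q\subset Q_0}f_Q$ in martingale differences. Each $f_Q$ has mean zero, so Lemma~\ref{lem:trace} gives
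$$\Big|\int f_Qw\ud\mu\Big|\lesssim l(Q)^{1/2}\|f_Q\|_2\|\nabla w\|_{L_2(\Omega\cap B_Q)},$$
where $B_Q$ is a ball of radius $Cl(Q)$ centered in $Q$. In each generation these balls have bounded overlap. By the Cauchy--Schwarz inequality,
$$a_f(p,r)^2\lesssim r^{-3}\sum_{Q\subset Q_0}(l(Q)/r)^{1/2}\|f_Q\|_2^2.$$
After integration in $p$ and $r$, each cube has weight $O(1)$, and only cubes in $B(p_0,CR)$ occur. The orthogonality of the $f_Q$ finishes the proof.
\end{proof}

We need the regularity of the Neumann problem at a flat boundary. This is classical \cite{KN}, and we recall the argument.

\begin{lemma}\label{lem:neumann}
Let $P$ be a vertical half-space with $\zero\in\partial P$. Suppose that $v$ and $\nabla v$ have norm at most $1$ in $L_2(P\cap B(\zero,1))$, and that $\int_P\nabla v\cdot\nabla w=0$ for all $w\in\Lip_c(B(\zero,1))$. Then $v$ is smooth up to the boundary in a fixed neighborhood of $\zero$, with absolute bounds on each derivative.
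\end{lemma}
\begin{proof}
After a rotation, $P=\{y>0\}$. Translations in $x$ and $z$ commute with $X$ and $Y$. Mollifying in these variables, we reduce to proving a priori bounds for smooth solutions. Norms below are $L_2$ norms on half-balls that shrink at each step.

Testing with $v$ times the square of a cutoff gives $\|\nabla v\|\lesssim\|v\|$. A translation by $h$ in $z$ is a commutator of the flows of $X$ and $Y$ for times $\pm|h|^{1/2}$, and it can be traced inside $P$ by increasing $y$ first. Hence $\|v(x,y,z+h)-v\|\lesssim|h|^{1/2}\|\nabla v\|$. Differences of solutions are solutions, so third differences in $z$ have norm $O(|h|^{3/2}\|v\|)$. Therefore $\|Zv\|\lesssim\|v\|$. Now $Zv$ and $\partial_xv=Xv+yZv$ are solutions as well. By iteration, all derivatives in $x$ and $z$ of $v$ and of $Yv$ are bounded in $L_2$. The equation $\partial_y^2v=-X^2v$ bounds the remaining derivatives.
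\end{proof}

\begin{lemma}\label{lem:decay}
There are $\kappa\in(0,1)$ and $j\in\mathbb N$, depending only on $\lambda$, such that for all $p\in\Gamma$ and $r>0$,
$$\cE(p,\kappa r)\le\frac12\cE(p,r)+j\Big(a_N(p,r)+\sum_{i=0}^ja_s(p,2^ir)\Big).$$
\end{lemma}
\begin{proof}
We fix $\kappa$ at the end. Suppose that for each $j$ the inequality fails for some $\Omega_j$ and $u_j$. We may take $p=\zero$ and $r=1$. Write $B_t=B(\zero,t)$ and $\epsilon_j=\cE_j(\zero,1)$. Since $\cE_j(\zero,\kappa)\le\kappa^{-2}\epsilon_j$, we have $0<\epsilon_j\lesssim1$ and
\begin{equation}\label{eq:small-data}
a_{N_j}(\zero,1)+a_{s_j}(\zero,2^i)=o(\epsilon_j)\qquad\text{for each fixed }i\ge0.
\end{equation}
We pass to subsequences freely. In particular, $\phi_j\to\phi$ locally uniformly.

\emph{The limit domain.} The minimizing constants in $a_{s_j}(\zero,2^i)$ are bounded, as one sees by testing with a bump function. Let $\sigma_i$ be their limit. By \eqref{eq:normal}, $(X+\sigma_iY)\chi=0$ in $B_{2^i}$, so $\sigma_i=\sigma$ is independent of $i$. We now argue as in \cite{FSS01}. Conjugating $Y\chi\ge0$ by the flow of $X+\sigma Y$ gives $(Y+tZ)\chi\ge0$ for all $t\in\R$. Thus $Z\chi=0$, and $\Omega=\{y>\sigma x\}$.

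\emph{The limit function.} Let $v_j=(u_j-\ell_j)/\epsilon_j$, where $\ell_j$ is affine and $\nabla\ell_j$ is the minimizer in $\cE_j(\zero,1)$. Then $\|\nabla v_j\|_{L_2(\Omega_j\cap B_1)}=1$. By Lemma~\ref{lem:trace}, we can choose the constant term of $\ell_j$, and a radius $\rho=\rho(\lambda)$, so that $v_j$ has norm $O(1)$ in $L_2(\Omega_j\cap B_\rho)$ and the integral of $v_j^2$ over $B_\rho\cap\{0<y-\phi_j<\tau\}$ is $O(\tau)$. Together with interior estimates for harmonic functions, this gives a function $v$ such that $\chi_jv_j\to\chi v$ strongly and $\chi_j\nabla v_j\to\chi\nabla v$ weakly in $L_2(B_\rho)$.

The flux of $v_j$ is $(N_j-n_j\cdot\nabla\ell_j)/\epsilon_j$. By \eqref{eq:small-data}, there are constants $m_j$ such that, uniformly in $w\in\Lip_c(B_1)$,
\begin{equation}\label{eq:almost-neumann}
\Big|\int_{\Omega_j}\nabla v_j\cdot\nabla w+m_j\int w\ud\mu_j\Big|\le o(1)\|\nabla w\|_{L_2(\Omega_j)}.
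\end{equation}
Testing with a bump function shows that $m_j\to m$ with $|m|\lesssim1$. So $v$ has constant flux $m$, and Lemma~\ref{lem:neumann} applies to $v-my$ after rescaling. Let $\ell$ be the affine function with $\ell(\zero)=v(\zero)$ and $\nabla\ell=\nabla v(\zero)$. Then $(-\sigma,1)\cdot\nabla\ell=m$, and $|v(q)-\ell(q)|\lesssim\|q\|^2$ in a neighborhood of $\zero$ that depends only on $\lambda$.

\emph{The contradiction.} The flux of $\ell$ through $\Gamma_j$ is $m+(\sigma-s_j)X\ell$. Integration along $Y$ gives $|\int w\ud\mu_j|\lesssim\|\nabla w\|_{L_2(\Omega_j)}$ for $w\in\Lip_c(B_1)$. Hence $v_j-\ell$ satisfies \eqref{eq:almost-neumann} with $0$ in place of $m_j$. Test this with $\eta^2(v_j-\ell)$, where $\eta$ is a cutoff between $B_\kappa$ and $B_{2\kappa}$. We obtain
$$\limsup_j\|\nabla(v_j-\ell)\|_{L_2(\Omega_j\cap B_\kappa)}\lesssim\kappa^{-1}\|v-\ell\|_{L_2(\Omega\cap B_{2\kappa})}\lesssim\kappa^3.$$
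Thus $\limsup_j\cE_j(\zero,\kappa)/\epsilon_j\le C\kappa$, with $C$ independent of $\kappa$. This is a contradiction if $\kappa$ is small enough that $C\kappa<1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:excess}]
Let $A(p,r)$ be the last term in Lemma~\ref{lem:decay}, so that $\cE(p,\kappa r)^2\le\frac12\cE(p,r)^2+2A(p,r)^2$. Integrate over $t<r<R$, use $\cE\lesssim1$ to absorb the first term on the right, and let $t\to0$. This gives
$$\int_0^R\cE(p,r)^2\dr\lesssim1+\int_0^RA(p,r)^2\dr.$$
Now apply Lemma~\ref{lem:alpha} to the bounded functions $N$ and $s$.
\end{proof}

\section{Upper bounds on $\beta$--numbers}\label{sec:upper-beta}

For a signed measure $\nu$, let $\nu(p,r)=r^{-3}\int\eta_{p,r}\ud\nu$, where $\eta_{p,r}(q)=(1-d(p,q)/r)_+$. For a closed set $F$, write $d_F=d(\cdot,F)$.

\begin{prop}\label{prop:necessity}
Let $\nu$ be a finite signed measure on $\Gamma$ and let $F\subset\Gamma$ be compact. Suppose that $T_*\nu(p)\le1$ and $|\nu|(B(p,r))\le r^3$ for all $p\in F$ and $r>0$. Then, for $p_0\in F$ and $R>0$,
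$$\int_{F\cap B(p_0,R)}\int_0^R|\nu(p,r)|^2\beta(p,r)^2\dr\ud\mu(p)\lesssim R^3.$$
\end{prop}
\begin{proof}
\emph{Sawtooth domains.} Let $\lambda'=(1+\lambda)/2$ and
$$\Omega^\pm=\{p:\pm(y(p)-y(q))>\lambda'd(p,q)\text{ for some }q\in F\}.$$
Then $\Omega^+=\{y>h\}$, where $h(p)=\min_{q\in F}(y(q)+\lambda'd(p,q))$ is $\lambda'$--Lipschitz. So $\partial\Omega^+$ is a $\lambda'$--intrinsic Lipschitz graph. For $q\in\Gamma$ we have $0\le h(q)-y(q)\le2d_F(q)$. Hence $\partial\Omega^+$ contains a point $q^+=qY^t$ with $0\le t\lesssim d_F(q)$. The same holds for $\Omega^-$, with a point $q^-$ below $q$. In particular, both boundaries contain $F$, and the maps $q\mapsto q^\pm$ preserve the measure $\mathrm dx\ud z$.

Let $p\in\Omega^\pm$, let $q\in F$ be as in the definition, and let $q'\in\Gamma$. Then
$$\lambda'd(p,q)\le|y(p)-y(q)|\le(1+\lambda)d(p,q')+\lambda d(p,q).$$
Thus $d(p,\Gamma)\gtrsim d_F(p)$. By \eqref{eq:cz}, the function $u=\nu*\Psi$ satisfies $|\nabla u|\lesssim1$ in $\Omega^\pm$. By Lemma~\ref{lem:trace}, it has Lipschitz extensions $u^\pm$ to the closures. For $q\in F$, dominated convergence shows that $u(qY^t)$ tends to the absolutely convergent integral $(\nu*\Psi)(q)$ as $t\to0^\pm$. So $u^+=u^-$ on $F$, and therefore
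\begin{equation}\label{eq:match}
|u^+(q^+)-u^-(q^-)|\lesssim d_F(q)\qquad(q\in\Gamma).
\end{equation}

\emph{The remaining region.} Fix $p\in F$ and $r>0$, and let
$$e(p,r)=r^{-4}\int_{B(p,C_1r)}d_F\ud\mu\lesssim1,$$
where $C_1=C_1(\lambda)$ is large. Let $\mathcal T=\HH\setminus(\Omega^+\cup\Omega^-)$. Cover $\Gamma\setminus F$ by balls $B(q_i,r_i)$ with $q_i\in\Gamma$ and $r_i=d_F(q_i)/2$, such that the balls $B(q_i,r_i/5)$ are disjoint. Up to a null set, $\mathcal T$ is covered by the balls $B(q_i,Cr_i)$. Integrating \eqref{eq:cz}, based at a point of $F$ nearest to $q_i$, gives
$$\int_{B(q_i,Cr_i)}(1+|\nabla u|)\lesssim r_i^4\lesssim\int_{B(q_i,r_i/5)}d_F\ud\mu.$$
Only balls with $r_i\lesssim r$ are needed to cover $\mathcal T\cap B(p,r)$. Hence
\begin{equation}\label{eq:tents}
\int_{\mathcal T\cap B(p,r)}(1+|\nabla u|)\lesssim r^4e(p,r).
\end{equation}

\emph{Comparing the two sides.} Let $\cE^\pm$ be the excess of $u$ in $\Omega^\pm$ at $(p,C_1r)$, let $c^\pm$ be the minimizing vectors, and put $A=\cE^++\cE^-+e(p,r)$. By Lemma~\ref{lem:trace}, there are affine functions $\ell^\pm$ with $\nabla\ell^\pm=c^\pm$ and
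$$\int_{B(p,r)}|u^\pm(q^\pm)-\ell^\pm(q^\pm)|\ud\mu(q)\lesssim r^4\cE^\pm.$$
With \eqref{eq:match}, this gives $\int_{B(p,r)}|\ell^+-\ell^-|\ud\mu\lesssim r^4A$. Using the plane $\{\ell^+=\ell^-\}$ in the definition of $\beta$, we find
$$|c^+-c^-|\,\beta(p,r)\lesssim A.$$
On the other hand, $\Delta u=\nu$, so
$$r^3\nu(p,r)=-\int_\HH(\nabla u-c^-)\cdot\nabla\eta_{p,r}.$$
Splitting the integral over $\Omega^+$, $\Omega^-$ and $\mathcal T$, and using \eqref{eq:tents}, we get $|\nu(p,r)|\lesssim|c^+-c^-|+A$. Since $\beta\lesssim1$, it follows that
$$|\nu(p,r)|\,\beta(p,r)\lesssim\cE^++\cE^-+e(p,r).$$
The terms $\cE^\pm$ satisfy the required estimate by Proposition~\ref{prop:excess}. For the last term, $e^2\lesssim e$, and Fubini's theorem gives
$$\int_{F\cap B(p_0,R)}\int_0^Re(p,r)\dr\ud\mu(p)\lesssim\int_{B(p_0,CR)\setminus F}d_F(q)\int_{d_F(q)/C_1}^\infty\frac{\mathrm dr}{r^2}\ud\mu(q)\lesssim R^3.\qedhere$$
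\end{proof}

\section{Upper bounds on the Riesz transform}\label{sec:upper-T}

In this section, an integral over scales is zero if its lower limit exceeds its upper limit.

\begin{prop}\label{prop:sufficiency}
Let $F\subset\Gamma$ be closed and nonempty, let $R_0>0$, and suppose that
$$\int_{B(p_0,R)}\int_{d_F(p)}^R\beta(p,r)^2\dr\ud\mu(p)\le\Lambda R^3\qquad(p_0\in\Gamma,\ 0<R\le R_0).$$
Then the operators $T_t-T_{R_0}$, $0<t<R_0$, have norm $\lesssim1+\Lambda$ on $L_2(F)$. If $F=\Gamma$, they have norm $\lesssim1+\Lambda^{1/2}$. Moreover, for $f\in L_1(\Gamma)$, the limit $\lim_{t\to0}T_tf$ exists almost everywhere on $F$.
\end{prop}

\subsection{Reduction to a vertical derivative}
It suffices to treat the complex kernel $K=(X-iY)\Psi$. Let $\widehat K(v)=K(v^{-1})$, $b=-s+i$ and $\DR=\XR+i\YR$. By \eqref{eq:normal}, $b\mu=(X+iY)\chi$. Since $\Psi(v^{-1})=\Psi(v)$ and $[\XR,\YR]=-Z$, away from $\zero$ we have
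$$\widehat K=-(\XR-i\YR)\Psi,\qquad\DR\widehat K=-iZ\Psi,\qquad K=-\widehat K-Z\big((y+ix)\Psi\big).$$
So for either choice of $k\in\{K,\widehat K\}$, we have $\DR k=ZM$, where $M$ is smooth away from $\zero$, even, and homogeneous of degree $-2$.

Choose $\psi\in C_c^\infty(1,2)$ with $\int\psi(t)\frac{\mathrm dt}t=1$ and $\int\psi(t)\ud t=\int t\psi(t)\ud t=0$. Put
$$m=M\psi(\|\cdot\|),\qquad G_r=\chi*m_r,\qquad H_r=r^2ZG_r.$$
Let $\zeta^t(v)=\int_0^{\|v\|/t}\psi(\tau)\frac{\mathrm d\tau}\tau$. This function vanishes on $B(\zero,t)$ and equals $1$ outside $B(\zero,2t)$. Also, $\zeta^t-\zeta^R=\int_t^R\psi(\|\cdot\|/r)\dr$. Moving the derivative from $\chi$ to the kernel, we obtain, for $t\le R$,
\begin{equation}\label{eq:reduction}
(b\mu)*\big(k(\zeta^t-\zeta^R)\big)=\int_t^RH_r\dr+\chi*\xi_t-\chi*\xi_R,
\end{equation}
where $\xi=k\DR\zeta^1-MZ\zeta^1\in C_c^\infty(\HH)$ is even. The last two terms are $O(1)$.

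\begin{lemma}\label{lem:flat}
Let $P=\{\ell>0\}$, where $\ell$ is affine and $|\nabla\ell|=1$. Then $\one_P*m_r=g(\ell/r)$, where $g$ is smooth, its derivatives are bounded independently of $P$, and $g(0)=g'(0)=g''(0)=0$.
\end{lemma}
\begin{proof}
Let $\ell_0$ be the linear part of $\ell$. Then $g(h)=\int_{\{\ell_0<h\}}m$, and $g'(h)$ is the integral of $m$ over the plane $\{\ell_0=h\}$. As $m$ is even, $g'$ is even and $g''(0)=0$. In polar coordinates on $\{\ell_0<0\}$ and on $\{\ell_0=0\}$, the numbers $g(0)$ and $g'(0)$ are multiples of $\int t\psi(t)\ud t$ and $\int\psi(t)\ud t$.
\end{proof}

\subsection{Estimates on vertical lines}
Let $P_r$ denote convolution in $z$ with $r^{-2}\varrho(z/r^2)$, where $\varrho\in C_c^\infty(-1,1)$ is nonnegative and has integral $1$. By \eqref{eq:height}, we can take its support so small that $P_rf(p)$ involves only points of $\Gamma$ within distance $r$ of $p$. Let $\phi_r=P_r\phi$ and
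$$\widetilde G_r(x,z)=G_r(x,\phi_r(x,z),z).$$
For $p\in\Gamma$ with $\Pi(p)=(x,z)$, let $\Sigma_r(p)$ be the segment from $p$ to $(x,\phi_r(x,z),z)$. It has length $O(r)$. Fix $C_0$ so that $B(q,2r)\subset B(p,C_0r)$ for all $q\in\Sigma_r(p)$, and let $L=L_{p,C_0r}$. With $C$ large and $\beta_r^*=\beta^*(\cdot,Cr)$, put
$$\Theta_r(p)=\beta_r^*(p)+r^{-2}\int_{-r^2}^{r^2}\beta_r^*(x,z+z')\ud z'+\Big(r^{-3}\int_{B(p,Cr)}(\beta_r^*)^2\ud\mu\Big)^{1/2}\lesssim1.$$
Since $L$ does not depend on $z$, Lemma~\ref{lem:telescope} shows that, at $p$,
\begin{equation}\label{eq:theta}
\frac{|\phi-L|+|\phi_r-L|}r+r|\partial_z\phi_r|+r^3|\partial_z^2\phi_r|+\Big(r^{-5}\int_{V(p,C_0r)}|\phi-L|^2\Big)^{1/2}\lesssim\Theta_r(p).
\end{equation}
In particular, $\chi$ and the indicator of $\{y>L(x)\}$ differ by $O(r^4\Theta_r(p))$ in $L_1(B(p,C_0r))$. By Lemma~\ref{lem:flat} and \eqref{eq:theta},
$$r^{i+2j}|Y^iZ^jG_r(q)|\lesssim\Theta_r(p)\qquad(q\in\Sigma_r(p),\ i+j\le2).$$
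The chain rule and the mean value theorem now give, on $\Gamma$,
\begin{gather}
H_r=r^2\partial_z\widetilde G_r+e_r,\qquad r^{2j}|\partial_z^j\widetilde G_r|\lesssim\Theta_r\quad(j=0,1,2),\label{eq:split}\\
|e_r(p)|\lesssim\Theta_r(p)\sup_{\Sigma_r(p)}\big(r|YG_r|+r^3|YZG_r|\big)\lesssim\Theta_r(p)^2.\label{eq:error}
\end{gather}
The following refinement is needed only for the exponent $1/2$.

\begin{lemma}\label{lem:cubic}
We have $|e_r(p)|\lesssim\Theta_r(p)\big(a_s(p,Cr)+\Theta_r(p)^2\big)$.
\end{lemma}
\begin{proof}
Let $\omega$ be $Ym$ or $YZm$, and let $q\in\Sigma_r(p)$. By \eqref{eq:error}, it suffices to prove $|\chi*\omega_r(q)|\lesssim a_s(p,Cr)+\Theta_r(p)^2$. After a left translation and a dilation, $q=\zero$ and $r=1$. Let $\sigma$ be the slope of $L$ and let $f=\phi-\sigma x$. By \eqref{eq:theta}, $\int_{V(\zero,2)}f^2\lesssim\Theta_1(p)^2$.

The function $\widehat\omega(v)=\omega(v^{-1})$ is odd, and Lemma~\ref{lem:flat} gives
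\begin{equation}\label{eq:halfspaces}
\int_{\{y>\tau x\}}\widehat\omega=0\qquad\text{for all }\tau\in\R.
\end{equation}
Let $\omega^0(x,z)=\widehat\omega(x,\sigma x,z)$. Integrating in $y$ between $\sigma x$ and $\phi$, we get
$$\chi*\omega(\zero)=-\int\omega^0f\ud x\ud z+O(\Theta_1(p)^2).$$
In the coordinates $(x,z+\sigma x^2/2)$, the function $\omega^0$ is odd in $x$, and the field $\partial_\sigma=\partial_x-\sigma x\partial_z$ is differentiation in the first variable. So $\omega^0=\partial_\sigma\omega^1$ for a smooth function $\omega^1$ supported in $V(\zero,2)$, with derivatives $O(1)$. Differentiating \eqref{eq:halfspaces} at $\tau=\sigma$ gives $\int\omega^1=-\int x\omega^0=0$. Finally, $\partial_\sigma f=s-\sigma+\frac12\partial_z(f^2)$, and therefore
$$-\int\omega^0f=\int\omega^1s-\frac12\int f^2\partial_z\omega^1.$$
The first term is $O(a_s(p,C))$ because $\omega^1$ has mean zero. The second is $O(\Theta_1(p)^2)$.
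\end{proof}

\subsection{Proof of Proposition~\ref{prop:sufficiency}}
For $0\le\epsilon<R_0$, let $\Phi=\max\{\epsilon,d_F/4\}$. This function is $\frac14$--Lipschitz. Fix $B=B(p_0,R)$ with $p_0\in\Gamma$ and $R\le R_0$.

\emph{Step 1: summing over scales.} For $j\in\{2,4\}$, Jensen's inequality and Fubini's theorem give
\begin{align*}
\int_{4B}\int_{\Phi/2}^R\Theta_r^j\dr\ud\mu
&\lesssim\int_{CB}\int_0^{CR}\beta(p,t)^j\min\Big\{1,\frac t{\Phi(p)}\Big\}\frac{\mathrm dt}t\ud\mu(p)\\
&\lesssim R^3+\int_{CB}\int_{d_F(p)}^R\beta(p,t)^j\frac{\mathrm dt}t\ud\mu(p).
\end{align*}
For $j=2$ this is $\lesssim(1+\Lambda)R^3$, and for $j=4$ it is $\lesssim R^3$ by \eqref{eq:sgl}. By \eqref{eq:error},
\begin{equation}\label{eq:error-sum}
\int_B\int_{\Phi/2}^R|e_r|\dr\ud\mu\lesssim(1+\Lambda)R^3.
\end{equation}
By Lemmas~\ref{lem:cubic} and \ref{lem:alpha} and the Cauchy--Schwarz inequality, we may replace $\Lambda$ by $\Lambda^{1/2}$ in \eqref{eq:error-sum}.

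For $r\le R$, let $\eta_r=P_r\one_{\{\Phi\le r\}\cap3B}$ and $h_r=\eta_r\widetilde G_r$. Then $\eta_r$ is supported in $\{\Phi\le2r\}\cap4B$, and $r^{2j}|\partial_z^j\eta_r|\lesssim1$ for $j\le2$. At a point of $B$, we have $\eta_r=1$ and $\partial_z\eta_r=0$ if $r\ge2\Phi$. Take the Fourier transform in $z$, with dual variable $\tau$, and put $w_r=(1+r^4\tau^2)|\widehat h_r|$. By \eqref{eq:split},
\begin{equation}\label{eq:w}
\int_0^R\|w_r\|_2^2\dr\lesssim(1+\Lambda)R^3.
\end{equation}
Let $W_t=\int_t^Rr^2\partial_zh_r\dr$. Since $\int_0^\infty\big(\frac{r^2\tau}{1+r^4\tau^2}\big)^2\dr\lesssim1$, the Cauchy--Schwarz inequality and Plancherel's theorem show that $W_t$ converges in $L_2$ to a function $W_0$ as $t\to0$, and that $\|W_0\|_2^2\lesssim(1+\Lambda)R^3$. If $\epsilon>0$, then on $B$,
$$\int_\Phi^RH_r\dr=W_0+\int_0^R\eta_re_r\dr+O(1),$$
because the scales between $\Phi/2$ and $2\Phi$ contribute $O(1)$. Hence
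\begin{equation}\label{eq:H-sum}
\int_B\Big|\int_\Phi^RH_r\dr\Big|\ud\mu\lesssim(1+\Lambda)R^3,
\end{equation}
and again $\Lambda$ may be replaced by $\Lambda^{1/2}$.

\emph{Step 2: boundedness.} We suppress the kernel away from $F$, following Nazarov, Treil and Volberg \cite{NTV02}. For $\epsilon>0$, let $S_\epsilon$ be the operator on $\Gamma$ with kernel
$$\big(K\,\zeta^{\Phi(p)}(1-\zeta^{R_0})\big)(q^{-1}p).$$
This kernel is bounded, and it satisfies the standard estimates uniformly in $\epsilon$ and $R_0$. Since $\Phi$ is $\frac14$--Lipschitz, replacing $\Phi(p)$ by $\Phi(q)$ changes it only where $d(p,q)\approx\Phi(p)$. So by \eqref{eq:reduction}, for $R\le R_0$, both $S_\epsilon(b\one_{B(p,R)})(p)$ and $S_\epsilon^t(b\one_{B(p,R)})(p)$ have the form $\int_{\Phi(p)}^RH_r(p)\dr+O(1)$, with $k=K$ and $k=\widehat K$ respectively. Thus \eqref{eq:H-sum} gives \eqref{eq:testing} for $R\le R_0$. The case $R>R_0$ follows by covering with balls of radius $R_0$.

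The $Tb$ theorem gives $\|S_\epsilon\|\lesssim1+\Lambda^{1/2}$; without Lemma~\ref{lem:cubic} and \eqref{eq:sgl} it gives $1+\Lambda$. At points of $F$, the operator $S_\epsilon$ is a smooth truncation between $\epsilon$ and $R_0$. It differs from the sharp truncation by at most a multiple of the Hardy--Littlewood maximal function. This proves the norm bounds.

\emph{Step 3: principal values.} The maximal truncations of $S_\epsilon$ are of weak type $(1,1)$ on $\Gamma$, uniformly in $\epsilon$. So $\sup_{t<R_0}|(T_t-T_{R_0})f|$ maps $L_1(\Gamma)$ into weak $L_1(F)$. It therefore suffices to prove convergence, for the kernel $K$, on the dense class of functions $b\eta$ with $\eta\in\Lip_c$. Subtracting $\eta(p)$ reduces this to the existence of
\begin{equation}\label{eq:pv}
\lim_{t\to0}\int_{t<d(p,q)\le R}K(q^{-1}p)b(q)\ud\mu(q)
\end{equation}
for almost every $p\in F\cap B$.

At almost every $p\in F$, the hypothesis gives $J(p)<\infty$, and so $\beta(p,t)\to0$. Every limit of the domains $\delta_{1/t}(p^{-1}\Omega)$ as $t\to0$ is then a vertical half-space $P$ with $\zero\in\partial P$. The rescaled measures $b\mu$ converge weakly to $(X+iY)\one_P$, and the rescaled measures $\mu$ converge to a measure that does not charge the unit sphere. Since $K$ is odd, the difference between the sharp and the smooth truncation at scale $t$ tends to $0$. Since $\xi$ is even, $\chi*\xi_t(p)\to\frac12\int\xi$. Also $H_t(p)\to0$. By \eqref{eq:reduction}, the limit \eqref{eq:pv} exists provided that $\int_t^RH_r(p)\dr$ converges along the sequence $t=2^{-j}$.

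Take $\epsilon=0$ in Step 1. On $F\cap B$, this integral is $W_t+\int_t^Re_r\dr$. The second term converges almost everywhere by \eqref{eq:error-sum}. For the first, the inequality
$$\big|\one_{r>t}-\widehat\varrho(t^2\tau)\big|\frac{r^2|\tau|}{1+r^4\tau^2}\lesssim\min\Big\{\frac tr,\frac rt\Big\}^2$$
gives $\|W_t-P_tW_0\|_2\lesssim\int_0^R\min\{t/r,r/t\}^2\|w_r\|_2\dr$. By \eqref{eq:w}, these norms are square summable over $t=2^{-j}$. Since $P_tW_0\to W_0$ almost everywhere, so does $W_{2^{-j}}$. \qed

\section{Proofs of Theorems~\ref{thm:example}, \ref{thm:norm} and \ref{thm:pointwise}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Proposition~\ref{prop:sufficiency}, with $F=\Gamma$ and $R_0\to\infty$, gives $\|T\|_\Gamma\lesssim1+\cC(\Gamma)^{1/2}$.

Conversely, suppose that $A=1+\|T\|_\Gamma$ is finite. Fix a system of dyadic cubes on $\Gamma$ \cite{HK}, in which the side lengths of successive generations have ratio $\delta$. Let $a(Q)$ be the supremum of $\beta(p,r)^2$ over $p\in Q$ and $\delta l(Q)\le r\le l(Q)$. Given a cube $Q_0$, let $p_0\in Q_0$ and $R=Cl(Q_0)$, and let $\nu=\mu|_{B(p_0,3R)}$. The $L_2$ bound for $T_*$ provides a compact set $F\subset Q_0$ with $\mu(F)\ge\mu(Q_0)/2$ on which $T_*\nu\lesssim A$. We have $\nu(p,r)\gtrsim1$ for $p\in F$ and $r\le R$. Proposition~\ref{prop:necessity}, applied to $\nu/(CA)$, gives
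$$\int_F\int_0^R\beta(p,r)^2\dr\ud\mu(p)\lesssim A^2\mu(Q_0).$$
Hence $\sum_{p\in Q\subset Q_0}a(Q)\le CA^2$ for all $p$ in a subset of $Q_0$ of measure at least $\mu(Q_0)/4$.

We finish with the John--Nirenberg argument of David and Semmes \cite{DS}. Stop at the maximal cubes $Q'\subset Q_0$ for which $\sum_{Q'\subset Q\subset Q_0}a(Q)>CA^2$. Their total measure is at most $\frac34\mu(Q_0)$. The cubes not contained in any of them contribute at most $CA^2\mu(Q_0)$ to $\sum a(Q)\mu(Q)$. Repeating this in each stopping cube, we get $\sum_{Q\subset Q_0}a(Q)\mu(Q)\le4CA^2\mu(Q_0)$. Thus $\cC(\Gamma)\lesssim A^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
Up to a null set, $\Gamma\setminus\Gamma_\infty$ is a countable union of compact sets $F$ on which $J$ is bounded. Let $F$ be such a set. If $p\in\Gamma$, if $p'$ is a nearest point of $F$, and if $r\ge d_F(p)$, then $\beta(p,r)\lesssim\beta(p',2r)$. So Proposition~\ref{prop:sufficiency} applies, with $R_0>\diam F$. It follows that $T$ is bounded in $L_2(F)$ and that principal values exist almost everywhere on $F$. This proves the first half of (1) and the ``if'' part of (2).

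Let $f\in L_1(\Gamma)$, and let $F\subset\{f\ne0\}$ be a compact set on which $T_*f$ and the Hardy--Littlewood maximal function of $f$ are bounded. Proposition~\ref{prop:necessity} applies to a multiple $\nu$ of $f\mu$. At Lebesgue points of $f$ in $F$, we have $\liminf_{r\to0}|\nu(p,r)|>0$. So $J<\infty$ almost everywhere on $F$. Such sets $F$ exhaust $\{f\ne0\}\cap\{T_*f<\infty\}$ up to a null set, which completes the proof of (1).

If $T$ is bounded in $L_2(E')$ for a compact set $E'\subset\Gamma$, then $T_*\one_{E'}<\infty$ almost everywhere on $E'$, by Section~\ref{sec:sio}. By (1), $\mu(E'\cap\Gamma_\infty)=0$. This completes the proof of (2).

For (3), let $u$ be Lipschitz in an open set $W\supset E$ and harmonic in $W\setminus E$. Lemma~\ref{lem:flux}, applied on both sides of $\Gamma$, shows that $\Delta u=g\mu$, where $g$ is bounded and vanishes off $E$. Let $\eta\in C_c^\infty(W)$ equal $1$ near $E$. Then $\Delta(\eta u)=g\mu+h$, with $h$ bounded and compactly supported. Hence
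$$(g\mu)*\Psi=\eta u-h*\Psi$$
is Lipschitz on $\HH$. In particular, a compact subset of $\Gamma$ that contains a non-removable set is non-removable. Moreover, \eqref{eq:cz} with $p'=pY^t$ shows that $T_*g$ is bounded on $\Gamma$. By (1), $g=0$ almost everywhere on $\Gamma_\infty$. If $\mu(E\setminus\Gamma_\infty)=0$, then $g=0$ and $u$ is harmonic in $W$. So $E$ is removable.

If $\mu(E\setminus\Gamma_\infty)>0$, then by (2), $T$ is bounded in $L_2(F)$ for some compact $F\subset E$ of positive measure. We apply \cite[Theorem 1.2]{CFO}, which states the following. If a nonzero Radon measure satisfies $\nu(B(p,r))\le Cr^3$, its support has locally finite $\cH^3$ measure, and $T$ is bounded in $L_2(\nu)$, then the support of $\nu$ is not removable. Taking $\nu=\mu|_F$, we conclude that $E$ is not removable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Since $(0,0)\in\cX$, Proposition~\ref{prop:generic} provides $(\phi,s)\in\cX$ with $\|s\|_\infty<\epsilon$ and $J=\infty$ almost everywhere on $\Sigma$. The set $\Sigma$ is compact and $\mu(\Sigma)=1$. All three properties now follow from Theorem~\ref{thm:pointwise}.
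\end{proof}

\end{document}
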